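\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sT}{\mathscr{T}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
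\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\divi}{div}

\title{\Large\bfseries An Infinite Reduced Whitehead Group\\ over a Complex Function Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use specialization and monodromy of unramified cohomology classes to construct a connected reductive group with infinitely many $R$-equivalence classes over the function field of a complex threefold. The same construction gives, for every prime $\ell$, a division algebra $D$ of degree $\ell^2$ over the function field of a complex fourfold such that $\SK_1(D)$ is infinite. The finiteness problem for $R$-equivalence on linear algebraic groups therefore has a negative answer for fields finitely generated over $\C$.
\end{abstract}

\section{Introduction}
One of the main birational invariants of a connected linear algebraic group $G$ over a field $F$ is the group $G(F)/R$ of rational points modulo $R$-equivalence. When $G=\SL_1(D)$ for a central simple algebra $D$, it equals the reduced Whitehead group $\SK_1(D)$ by a theorem of Voskresenski\u{\i} \cite[\S 18.2]{Vos98}. Platonov showed that this group can be non-trivial \cite{Pla76a}, and even infinite over suitable large fields \cite{Pla76b}. The finiteness problem asks whether $G(F)/R$ is finite when $F$ is finitely generated, either over $\Q$ or over an algebraically closed field such as $\C$. For background on this circle of questions, see \cite{Gil09} and \cite{CT23}.

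The answer is positive for tori (\cite{CS77}, \cite{CGP04}), and Gille \cite{Gil97} proved finiteness over number fields. Colliot-Th\'el\`ene, Gille and Parimala \cite{CGP04} proved it over function fields of complex surfaces, for groups without factors of type $E_8$. For a biquaternion algebra over a field $K$, a theorem of Rost embeds $\SK_1$ in $H^4(K,\Z/2)$ (see \cite{Mer95}), so it vanishes if $K$ has transcendence degree at most three over $\C$.

In this paper we show that finiteness fails one dimension above each of the last two results.

\begin{theorem}
\label{thm:intro}
Let $\ell$ be a prime. There are a complex K3 surface $S$ and a complex elliptic curve $E$ such that the field $F=\C(S\times E)$ has the following properties.
\begin{enumerate}[i)]
\item There is a connected reductive group $G$ over $F$, with all simple factors of type $A_{\ell-1}$, such that $G(F)/R$ is infinite.
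\item There is a central division algebra $D$ of degree $\ell^2$ over $F(t)$ such that $\SK_1(D)$ is infinite. For $\ell=2$ it is a biquaternion algebra.
\end{enumerate}
\end{theorem}

By Weil restriction one also gets examples over purely transcendental extensions of $\C$, see Corollary~\ref{cor:rational}. Our points are defined over larger and larger finite extensions of a field of definition of $G$, so the theorem does not decide the problem for fields finitely generated over $\Q$.

The $R$-equivalence classes are distinguished by unramified cohomology in degree three. The fact that such cohomology groups can be infinite is closely tied to the infinitude of Chow groups modulo $\ell$, proved for certain abelian threefolds by Schoen \cite{Sch02}, Rosenschon and Srinivas \cite{RS10} and Totaro \cite{Tot16}. Those theorems do not directly give points on a group. For this we need classes of the special form $(\mu)\cup\alpha$, with a fixed Brauer class $\alpha$, whose corestrictions along a cyclic extension are still infinite in number. We obtain them from a K3 surface with two genus one fibrations. Two ideas in the proof come from earlier work. Non-vanishing is proved by Gabber's specialization argument \cite[Appendix]{CT02}, see also \cite{CT19}. The use of isogenies to move branch points in a moduli space goes back to Nori \cite{Nor89}.

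Section~\ref{sec:prelim} contains the general results, and reduces Theorem~\ref{thm:intro} to showing that one cohomological invariant takes infinitely many values. In Section~\ref{sec:example} we construct the example and prove this by a monodromy argument.

\section{\texorpdfstring{$R$}{R}-equivalence and specialization}
\label{sec:prelim}
\subsection{Unramified cohomology}
We fix a prime $\ell$ and a primitive $\ell$-th root of unity in $\C$. All fields will contain $\C$. We write $H^i(K)=H^i(K,\Z/\ell)$, so that $H^1(K)=K^*/K^{*\ell}$ and $H^2(K)=\Br(K)[\ell]$. The class of $u\in K^*$ is denoted by $(u)$. Our references for the following facts are \cite{CT95} and \cite[Chapter 6]{GS17}.

A discrete valuation $v$ on $K$, trivial on $\C$ and with residue field $\kappa$, has a residue map $\partial_v\colon H^i(K)\to H^{i-1}(\kappa)$. A class $\alpha$ with $\partial_v\alpha=0$ has a value $\alpha(v)\in H^i(\kappa)$, and
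\begin{equation}
\label{eq:residue}
\partial_v\big((u)\cup\alpha\big)=v(u)\,\alpha(v).
\end{equation}
A class in $H^i(K(z))$ with trivial residue at every closed point of $\A^1_K$ comes from $H^i(K)$. If a $K$-variety $Y$ has a smooth rational point, then $H^i(K)\to H^i(K(Y))$ is injective. In particular, the cohomology of a function field over an algebraically closed field injects under extension of the ground field.

For a smooth projective variety $Y$ over $k$, the unramified cohomology $H^i_{nr}(Y)$ consists of the classes in $H^i(k(Y))$ with trivial residue along every prime divisor of $Y$. Such classes can be evaluated at points, and evaluation followed by corestriction gives the Merkurjev pairing
\[\CH_0(Y)\times H^i_{nr}(Y)\to H^i(k),\]
see \cite[Section 2.4]{Mer08} or \cite[Section 5]{Sch21}. It implies the following standard rigidity statement.

\begin{lemma}
\label{lem:rigidity}
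Let $S$ be a smooth projective variety and $E$ an elliptic curve over an algebraically closed field $k$. For every $e\in E(k)$, the translation $\tau_e$ acts trivially on $H^i_{nr}(S\times E)$.
\end{lemma}
\begin{proof}
Set $Y=S\times E$ and $K=k(Y)$, and let $\delta\in Y(K)$ be the generic point. Choose $e'\in E(k)$ with $\ell e'=e$. Then $[e]-[0]=\ell([e']-[0])$ in $\CH_0(E)$. Pushing forward along the orbit map $E_K\to Y_K$ of $\delta$, we see that $[\tau_e\delta]-[\delta]$ is divisible by $\ell$ in $\CH_0(Y_K)$. Its pairing with the base change of $\beta\in H^i_{nr}(Y)$ is therefore zero. This pairing equals $\tau_e^*\beta-\beta$.
\end{proof}

\subsection{Reduced norms and \texorpdfstring{$R$}{R}-equivalence}
\begin{definition}
Let $G$ be a connected linear algebraic group over $F$. Two points of $G(F)$ are \emph{$R$-equivalent} if they are the values at $0$ and $1$ of a rational map $\A^1_F\dashrightarrow G$ defined at these two points. For a central simple algebra $D$, the \emph{reduced Whitehead group} is
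\[\SK_1(D)=\{a\in D^*\mid \Nrd(a)=1\}/[D^*,D^*].\]
\end{definition}

We will produce reduced norms by the following theorem of Merkurjev and Suslin.

\begin{theorem}[{\cite[Theorem 12.2]{MS82}}]
\label{thm:MS}
Let $A$ be a central simple algebra of degree $\ell$ over $K$, with class $\alpha\in H^2(K)$. An element $u\in K^*$ is a reduced norm from $A$ if and only if $(u)\cup\alpha=0$ in $H^3(K)$.
\end{theorem}

Let $L/F$ be a cyclic extension of degree $\ell$, and let $\sigma$ generate its Galois group. Let $A$ be a central simple $F$-algebra of degree $\ell$ with class $\alpha$. We consider the group
\begin{equation}
\label{eq:G}
G=\big\{(\mu,a)\in \Res_{L/F}\Gm\times \Res_{L/F}\GL_1(A_L)\ \big|\ \Nrd(a)=\sigma(\mu)/\mu\big\}.
\end{equation}
It is an extension of the torus $\Res_{L/F}\Gm$ by $\Res_{L/F}\SL_1(A_L)$, so it is connected and reductive. Define a homomorphism $\rho\colon G(F)\to H^3(F)$ by
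\begin{equation}
\label{eq:rho}
\rho(\mu,a)=(N_{L/F}\,\mu)\cup\alpha=\cores_{L/F}\big((\mu)\cup\alpha\big).
\end{equation}

\begin{proposition}
\label{prop:R}
The homomorphism $\rho$ factors through $G(F)/R$.
\end{proposition}
\begin{proof}
Let $(\mu,a)\in G(F(z))$, and set $\theta=(N\mu)\cup\alpha\in H^3(F(z))$. Let $v$ be the valuation at a closed point of $\A^1_F$, with residue field $\kappa$. By \eqref{eq:residue} we have $\partial_v\theta=v(N\mu)\,\alpha_\kappa$. We claim that this is zero, and we may assume $\alpha_\kappa\neq0$.

The valuation $v$ is either inert or totally split in $L(z)$. If it is inert, then $v(N\mu)$ is divisible by $\ell$. Otherwise it has $\ell$ extensions $w$, which all have residue field $\kappa$ and are permuted transitively by $\sigma$. Since $\sigma(\mu)/\mu$ is a reduced norm, $(\sigma(\mu)/\mu)\cup\alpha=0$. Taking residues gives $w(\sigma\mu)\equiv w(\mu)\pmod \ell$ for every $w$. So the $\ell$ integers $w(\mu)$ are congruent to each other, and their sum $v(N\mu)$ is again divisible by $\ell$.

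It follows that $\theta$ comes from $H^3(F)$. If $(\mu,a)$ is defined at $0$ and $1$, the two values of $\rho$ are the values of $\theta$ at these points, so they agree.
\end{proof}

The same invariant detects elements of a reduced Whitehead group. Let $D$ be the tensor product of $A_{F(t)}$ with the cyclic algebra $(L(t)/F(t),\sigma,t)$. Explicitly,
\begin{equation}
\label{eq:D}
D=\bigoplus_{i=0}^{\ell-1}A_{L(t)}\,y^i,\qquad yay^{-1}=\sigma(a),\qquad y^\ell=t,
\end{equation}
where $\sigma$ acts trivially on $A$ and on $t$. The next proof is an instance of the valuation-theoretic method of Platonov \cite{Pla76a} and Ershov \cite{Ers82}.

\begin{proposition}
\label{prop:SK}
Assume that $A_L$ is a division algebra and that $\rho$ has infinite image. Then $D$ is a division algebra of degree $\ell^2$ over $F(t)$, and $\SK_1(D)$ is infinite.
\end{proposition}
\begin{proof}
The algebra $D$ embeds in the division ring $A_L((y;\sigma))$ of twisted Laurent series, so it is a division algebra. The centralizer of $L(t)$ in $D$ is $A_{L(t)}$. Hence for $(\mu,a)\in G(F)$ we have
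\[\Nrd_D(a)=N_{L/F}\big(\Nrd_{A_L}(a)\big)=N_{L/F}\big(\sigma(\mu)/\mu\big)=1.\]
Thus $(\mu,a)\mapsto a$ defines a homomorphism $G(F)\to\SK_1(D)$. It suffices to show that $\rho$ vanishes on its kernel.

Let $M=\Nrd(A_L^*)\subset L^*$ and $I=\{\sigma(\nu)/\nu\mid \nu\in M\}$. Send an element of $D^*$ whose Laurent series has lowest term $by^m$ to the class of $\Nrd_{A_L}(b)$ in $M/I$. This is a homomorphism, because $\sigma$ acts trivially on $M/I$, and so it kills $[D^*,D^*]$. Therefore, if $(\mu,a)\in G(F)$ and $a\in[D^*,D^*]$, then $\sigma(\mu)/\mu=\sigma(\nu)/\nu$ for some $\nu\in M$. We can then write $\mu=c\nu$ with $c\in F^*$, and
\[\rho(\mu,a)=(c^\ell)\cup\alpha+\cores_{L/F}\big((\nu)\cup\alpha\big)=0.\qedhere\]
\end{proof}

\subsection{Specialization of an elliptic curve}
From now on $\Omega$ denotes an algebraic closure of the rational function field $\C(j)$, and $E$ is the elliptic curve over $\Omega$ with invariant $j$. For a complex variety $S$, we abbreviate $S_\Omega\times_\Omega E$ to $S\times E$. The following is a case of Gabber's argument \cite[Appendix]{CT02}.

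\begin{proposition}
\label{prop:Gabber}
There is an isogeny $f\colon E'\to E$ of degree $\ell$, say with $\Omega(E')=\Omega(E)(\sqrt[\ell]{d})$, which has the following property. For every complex variety $S$ and every non-zero $\alpha\in H^i(\C(S))$, the class $(d)\cup\alpha$ is non-zero in $H^{i+1}(\Omega(S\times E))$.
\end{proposition}
\begin{proof}
The curve $E$ has potentially multiplicative reduction at $j=\infty$. So there are a finite extension $K$ of $\C(j)$, a discrete valuation ring of $K$ with residue field $\C$, and a smooth group scheme $\sE$ over this ring, whose generic fibre is a model $E_K$ of $E$ and whose special fibre is $\Gm$. We may assume that the $\ell$-torsion of $E_K$ is rational. The special fibre defines a valuation $w$ on $K(E)$ with residue field $\C(z)$.

Multiplication by $\ell$ defines a Kummer extension of $K(E)$. It is \'etale on $\sE$ and equals $z\mapsto z^\ell$ on the special fibre. Hence this extension is unramified at $w$, with residue extension $\C(\sqrt[\ell]{z})$. It therefore contains an $\ell$-th root of a $w$-unit $d\in K(E)$ whose residue is $z$ up to an $\ell$-th power. The curve $E'$ with function field $\Omega(E)(\sqrt[\ell]{d})$ is an \'etale cover of $E$ of degree $\ell$, and we choose an origin on it above the origin of $E$.

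If $(d)\cup\alpha$ vanishes over $\Omega(S\times E)$, then it vanishes over $K'(S\times E)$ for a finite extension $K'/K$. After base change of $\sE$ to a valuation ring of $K'$, the special fibre $S\times\Gm$ defines a valuation on $K'(S\times E)$ with residue field $\C(S)(z)$. The value of $(d)\cup\alpha$ there is $(z)\cup\alpha$. This class has residue $\alpha\neq0$ at $z=0$, a contradiction.
\end{proof}

\section{A particular reductive group}
\label{sec:example}
We now choose $F$, $L$ and $A$. They come from a K3 surface with two genus one fibrations. The first fibration gives the Brauer class $\alpha$, and the fibres of the second that are isogenous to $E'$ give points of $G(F)$. We refer to \cite{Huy16}, in particular Chapters 7 and 11, for the facts on K3 surfaces used below.

\subsection{Constructing the example}
\begin{lemma}
\label{lem:K3}
There is a complex projective K3 surface $X$ with genus one fibrations $p,q\colon X\to\P^1$ such that:
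\begin{enumerate}[i)]
\item the fibre classes $f_p,f_q$ form a basis of $\Pic(X)$, and $f_p\cdot f_q=\ell$;
\item all fibres of $p$ and $q$ are integral, and neither fibration has a section;
\item the $j$-invariant of the fibres of $q$ is not constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e_1,e_2$ and $e_1',e_2'$ be standard bases of two orthogonal hyperbolic planes in the K3 lattice. The vectors $e_1$ and $\ell e_2+e_1'$ are isotropic, have product $\ell$, and span a primitive sublattice. Let $T$ be its orthogonal complement. The period domain of $T$ is not covered by countably many proper linear subspaces. We can therefore choose a period that is neither orthogonal to a non-zero vector of $T$, nor an eigenvector of a non-scalar endomorphism of $T_\Q$. Surjectivity of the period map gives a projective K3 surface $X$ whose Picard lattice is the chosen sublattice.

This lattice has no classes of square $-2$. So, after a common change of sign, the two isotropic vectors are nef, and they are the fibre classes of genus one fibrations with integral fibres. There are no sections, since all intersection numbers on $X$ are divisible by $\ell$.

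Suppose that $q$ has constant $j$-invariant. It has a singular fibre since $X$ has Euler characteristic $24$, and this fibre must be cuspidal. So the $j$-invariant is $0$, and the Jacobian K3 surface of $q$ has an automorphism that multiplies its two-form by a primitive cube root of unity. The surface $X$ dominates this Jacobian rationally, so their rational transcendental Hodge structures are isomorphic. This contradicts the choice of the period.
\end{proof}

Let $S\to\P^1$ be the Jacobian fibration of $p$. It is a K3 surface with a section. Write $s$ for the coordinate on $\P^1$, and $X_\eta$ and $S_\eta$ for the generic fibres over $\C(s)$. The torsor $X_\eta$ has a zero-cycle of degree $\ell$ and no rational point, so its class in $H^1(\C(s),S_\eta)$ has order $\ell$. For each extension $K/\C(s)$ with $\Br(K)=0$, the Hochschild--Serre spectral sequence gives an isomorphism
\begin{equation}
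\label{eq:Brauer}
\Br(S_\eta\times_{\C(s)} K)\simeq H^1(K,S_\eta),
\end{equation}
which is functorial in $K$. Let $\alpha\in\Br(S_\eta)$ correspond to $X_\eta$. Since $p$ has no multiple fibres, $X_\eta$ lies in the Tate--Shafarevich group, which corresponds to $\Br(S)$ under \eqref{eq:Brauer} \cite[Section 11.5]{Huy16}. Thus
\[0\neq\alpha\in\Br(S)[\ell]=H^2_{nr}(S).\]
By de Jong's theorem that period equals index over the function field of a complex surface \cite{dJ04}, $\alpha$ is the class of a division algebra $A$ of degree $\ell$ over $\C(S)$.

Let $f\colon E'\to E$ and $d$ be as in Proposition~\ref{prop:Gabber}, and set
\[F=\Omega(S\times E),\qquad L=\Omega(S\times E')=F(\sqrt[\ell]{d}).\]
A generator $\sigma$ of $\Gal(L/F)$ is induced by a translation of $E'$. Since $E'$ has a rational point, $\alpha$ stays non-zero over $L$, so $A_L$ is a division algebra. We let $G$, $\rho$ and $D$ be given by \eqref{eq:G}, \eqref{eq:rho} and \eqref{eq:D} for the algebra $A_F$.

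Next we construct points of $G(F)$. Let $U\subset\P^1$ be the open set over which $q$ is smooth. For a point $u$ of $U$, write $X_u=q^{-1}(u)$ and let $J_u$ be its Jacobian. The restriction of $p$ to $X_u$ has degree $\ell$. Hence
\[\sT_u=\{x\in X_u\mid \sO_{X_u}(\ell x)\simeq p^*\sO(1)|_{X_u}\}\]
is a torsor under $J_u[\ell]$. These sets are the fibres of a finite \'etale cover $\sT\to U$.

Suppose we are given $u\in U(\Omega)$, a point $x\in\sT_u(\Omega)$, and a non-constant morphism $\varphi\colon E'\to X_u$. Choose a rational function $g_x$ on $X_u$ with divisor $p^*(\infty)-\ell x$, and define
\begin{equation}
\label{eq:mu}
\mu(\varphi,x)=(s-p\circ\varphi)\cdot\varphi^*g_x\in L^*.
\end{equation}
Here $s$ is a function on $S$, while $p\circ\varphi$ and $\varphi^*g_x$ are functions on $E'$. The element $\mu(\varphi,x)$ is well defined up to $\Omega^*$, so its class in $H^1(L)$ is well defined.

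\begin{proposition}
\label{prop:points}
Let $\mu=\mu(\varphi,x)$. The class $(\mu)\cup\alpha$ lies in $H^3_{nr}(S\times E')$, and there is an element $a\in A_L^*$ with $(\mu,a)\in G(F)$.
\end{proposition}
\begin{proof}
Let $S_\infty$ be the fibre of $S$ over $s=\infty$, and let $W=S\times_{\P^1}E'$, where $E'$ maps to $\P^1$ by $p\circ\varphi$. On $S\times E'$ we have
\[\divi(\mu)=W-S_\infty\times E'-\ell\,(S\times\varphi^*x).\]
By \eqref{eq:residue}, we must check that $\alpha$ vanishes at the generic points of $W$ and of $S_\infty\times E'$. For the second divisor this follows from Tsen's theorem, applied to the components of $S_\infty$.

The divisor $W$ is flat over $E'$. Its generic fibre is the base change of $S_\eta$ to $K=\Omega(E')$, which is an extension of $\C(s)$ through $p\circ\varphi$. The morphism $\varphi$ is a $K$-point of $X_\eta$, and $\Br(K)=0$ by Tsen's theorem. So $\alpha$ vanishes on this generic fibre by \eqref{eq:Brauer}. This proves the first claim.

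By Lemma~\ref{lem:rigidity}, the class $(\mu)\cup\alpha$ is fixed by $\sigma$. Since $\sigma$ also fixes $\alpha$, we get $(\sigma(\mu)/\mu)\cup\alpha=0$. Theorem~\ref{thm:MS} now shows that $\sigma(\mu)/\mu$ is a reduced norm from $A_L$.
\end{proof}

Consequently the image of $\rho$ contains all the classes
\[r(\varphi,x)=\big(N_{L/F}\,\mu(\varphi,x)\big)\cup\alpha\in H^3(F).\]

\begin{lemma}
\label{lem:values}
The classes $r(\varphi,x)$ have the following properties.
\begin{enumerate}[i)]
\item For fixed $u$, the class $r(\varphi,x)$ depends only on $x$ and on the isogeny $E'\to J_u$ induced by $\varphi$.
\item If the degree of $\varphi$ is prime to $\ell$, then there are $x,x'\in\sT_u(\Omega)$ with $r(\varphi,x)\neq r(\varphi,x')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any other morphism inducing the same isogeny has the form $\varphi\circ\tau_e$ with $e\in E'(\Omega)$, and $\mu(\varphi\circ\tau_e,x)=\tau_e^*\mu(\varphi,x)$. So i) follows from Proposition~\ref{prop:points} and Lemma~\ref{lem:rigidity} by taking corestrictions.

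For ii), choose $P\in E'[\ell]$ outside the kernel of $f$. The map $\varphi^*$ is bijective on the $\ell$-torsion of the Picard groups. We can therefore choose $x,x'\in\sT_u(\Omega)$ such that the divisor $Q=\varphi^*(x-x')$ is linearly equivalent to $[P]-[0]$. Then $\mu(\varphi,x')/\mu(\varphi,x)$ is a function on $E'$ with divisor $\ell Q$. Its norm $h\in\Omega(E)$ has divisor $\ell f_*Q$. Now
\[f_*Q\sim[f(P)]-[0]\not\sim0,\qquad f^*f_*Q\sim\ell([P]-[0])\sim0.\]
So $h$ is not an $\ell$-th power in $\Omega(E)$, but becomes one in $\Omega(E')$. By Kummer theory $(h)=i\,(d)$ with $i$ prime to $\ell$. Hence
\[r(\varphi,x')-r(\varphi,x)=i\,(d)\cup\alpha,\]
which is non-zero by Proposition~\ref{prop:Gabber}.
\end{proof}

\subsection{Proving that there are infinitely many classes}
The plan is to show that no finite extension of $\C(j)$ is large enough for its absolute Galois group to fix all the classes $r(\varphi,x)$. We begin with the topological monodromy of $\sT\to U$. By a \emph{meridian} around a point of a curve we mean a small circle around it, joined to the base point by a path. Fix $u\in U(\C)$, and let
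\[N=\ker\big(\pi_1(U,u)\to\SL(H_1(J_u,\Z))\big).\]

\begin{lemma}
\label{lem:monodromy}
The group $N$ acts transitively on $\sT_u$.
\end{lemma}
\begin{proof}
Let $\Gamma\subset\SL_2(\Z)$ be the monodromy group of $q$, and let $\mathfrak H$ be the upper half-plane. The non-constant map $j\colon U\to\C$ factors through $\Gamma\backslash\mathfrak H$. Away from a finite subset of $\C$, both $U$ and $\Gamma\backslash\mathfrak H$ are connected covering spaces, so the first maps onto the second. Thus $\Gamma$ has finite index, and $\P^1$ maps onto the compactification of $\Gamma\backslash\mathfrak H$. Every cusp is then the image of a pole of $j$. The fibre of $q$ at such a pole is integral, hence has a single node. Since the cusps are the $\Gamma$-orbits in $\P^1(\Q)$, every primitive vector of $H_1(J_u,\Z)$ is, up to sign, the vanishing cycle of a meridian around a nodal fibre. Choose meridians $\gamma_1,\gamma_2$ whose vanishing cycles $v_1,v_2$ form a basis. Their Picard--Lefschetz transformations generate $\SL_2(\Z)$. In particular $\Gamma=\SL_2(\Z)$.

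The group $\pi_1(U,u)$ acts on the $J_u[\ell]$-torsor $\sT_u$ by affine transformations, and $N$ acts by translations. These translations form a $\Gamma$-stable subgroup of $J_u[\ell]$, which is either zero or everything. Suppose it is zero. Then the image of $\pi_1(U,u)$ in the affine group is generated by the images of $\gamma_1$ and $\gamma_2$.

On a nodal fibre, the smooth locus is identified with $\Pic^1$, and $\Pic^0\simeq\C^*$ is divisible. So the fibre has a smooth point $x$ with $\sO(\ell x)\simeq p^*\sO(1)$. Multiplication by $\ell$ is \'etale on the relative Picard scheme of $q$, so $x$ extends to a section of $\sT$ over a small punctured disc. Hence $\gamma_i$ has a fixed point on $\sT_u$, and its fixed locus is an affine line over $\Z/\ell$ in the direction of $v_i$. The two lines are not parallel, so they meet in a point fixed by all of $\pi_1(U,u)$. This gives a section of $\sT\to U$, hence a section of $q$, contradicting Lemma~\ref{lem:K3}.
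\end{proof}

The following elementary fact lets us separate two sets of branch points.

\begin{lemma}
\label{lem:prime}
Given finitely many complex elliptic curves, there is a prime $n\neq\ell$ such that there is no isogeny of degree $n$ between any two of them, equal or not.
\end{lemma}
\begin{proof}
For each pair of curves, the degree is a positive definite integral quadratic form of rank at most two on the group of homomorphisms. A form of rank one represents at most one prime. A form of rank two and discriminant $-m$ can represent a prime $n\nmid 2m$ only if $-m$ is a square modulo $n$, and this fails when $n\equiv-1\pmod{4m}$. By Dirichlet's theorem, infinitely many primes satisfy these finitely many congruences.
\end{proof}

\begin{proposition}
\label{prop:transitive}
Let $K_1\subset\Omega$ be a finite extension of $\C(j)$, and fix a model of $E'$ over $K_1$. There are a finite extension $K_2\subset\Omega$ of $K_1$, a point $u\in U(K_2)$ and an isogeny $\psi\colon E'\to J_u$ defined over $K_2$, such that the degree of $\psi$ is prime to $\ell$ and $\Gal(\Omega/K_2)$ acts transitively on $\sT_u(\Omega)$.
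\end{proposition}
\begin{proof}
Let $Y=\Gamma(3)\backslash\mathfrak H$ be the modular curve of level three, with universal elliptic curve $\sE\to Y$. Its fundamental group $\Gamma(3)$ acts faithfully on the first homology of a fibre. We may enlarge $K_1$ so that the $3$-torsion of $E'$ is rational. Since $j(E')\notin\C$, the field $K_1$ is then a finite extension of $\C(Y)$, and $E'$ is the pullback of $\sE$. Let $Y_1\to Y$ be the normalization of $Y$ in $K_1$, and let $Z_1\subset Y$ be its finite set of branch points.

Choose a finite set $\Delta\subset\C$ containing $0$ and $1728$, such that $j\colon U\to\C$ is finite \'etale over $\C\setminus\Delta$. For a prime $n$, let $Z\subset Y$ be the finite set of points $y$ for which $\sE_y$ has an isogeny of degree $n$ to a curve with invariant in $\Delta$. By Lemma~\ref{lem:prime} we can choose $n\neq\ell$ such that
\begin{equation}
\label{eq:disjoint}
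Z\cap Z_1=\emptyset.
\end{equation}

Let $\Sigma$ be the curve parametrizing triples $(y,u,\psi)$, where $y\in Y$, $u\in U$ and $\psi\colon\sE_y\to J_u$ is an isogeny of degree $n$. For given $u$, such a triple amounts to a sublattice of index $n$ in $H_1(J_u,\Z)$ together with a level three structure on it. So $\Sigma\to U$ is finite \'etale, and loops in $N$ lift to loops in $\Sigma$. The projection $\Sigma\to Y$ has finite fibres. By the choice of $\Delta$, it is finite \'etale over $Y\setminus Z$.

Let $B$ be a connected component of the part of $Y_1\times_Y\Sigma$ lying over $Y\setminus(Z\cup Z_1)$. Choose a base point on $B$, and use its images as base points on the other curves. We claim that the image of $\pi_1(B)\to\pi_1(U)$ contains $N$.

Let $\gamma\in N$. Lift it to a loop $\tilde\gamma$ in $\Sigma$, and move $\tilde\gamma$ off the finitely many points above $Z$. Let $\epsilon$ be its image in $Y\setminus Z$. The isogeny $\psi$ identifies the local systems $H_1(\sE_y,\Q)$ and $H_1(J_u,\Q)$ on $\Sigma$. So $\epsilon$ has trivial monodromy on $H_1(\sE_y,\Z)$, and is therefore null-homotopic in $Y$. It follows that $\epsilon$ is homotopic in $Y\setminus Z$ to a product $\epsilon'$ of meridians around points of $Z$ and their inverses. We choose these meridians to avoid $Z_1$. By \eqref{eq:disjoint} each of them acts trivially on the fibre of $Y_1\to Y$, so $\epsilon'$ lifts to a loop in $Y_1$. Its lift to $\Sigma$ is a loop homotopic to $\tilde\gamma$. Together these lifts give a loop in $B$ that maps to $\gamma$, which proves the claim.

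By Lemma~\ref{lem:monodromy}, the \'etale cover $B\times_U\sT$ of $B$ is connected. We take $K_2=\C(B)$, embedded in $\Omega$ over $K_1$, and let $u$ and $\psi$ be given by the generic point of $B$.
\end{proof}

\begin{proposition}
\label{prop:infinite}
The homomorphism $\rho\colon G(F)\to H^3(F)$ has infinite image.
\end{proposition}
\begin{proof}
Choose models of $E$, $E'$ and $f$ over a finite extension $K\subset\Omega$ of $\C(j)$. Since $S$ is defined over $\C$, the group $\Gal(\Omega/K)$ acts on $F$, on $L$ and on their cohomology. This action commutes with $N_{L/F}$ and fixes $\alpha$. Each class in $H^3(F)$ comes from $K'(S\times E)$ for a finite extension $K'/K$, so it is fixed by an open subgroup.

Suppose that the image of $\rho$ is finite. Then there is a finite extension $K_1/K$ such that $\Gal(\Omega/K_1)$ fixes all the classes $r(\varphi,x)$. Let $K_2$, $u$ and $\psi$ be as in Proposition~\ref{prop:transitive}, and choose a morphism $\varphi\colon E'\to X_u$ over $\Omega$ inducing $\psi$. For $\gamma\in\Gal(\Omega/K_2)$, the conjugate morphism $\gamma\varphi$ also induces $\psi$. So \eqref{eq:mu} and Lemma~\ref{lem:values}~i) give
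\[r(\varphi,x)=\gamma\big(r(\varphi,x)\big)=r(\gamma\varphi,\gamma x)=r(\varphi,\gamma x)\]
for all $x\in\sT_u(\Omega)$. As the action on $\sT_u(\Omega)$ is transitive, $r(\varphi,x)$ does not depend on $x$. This contradicts Lemma~\ref{lem:values}~ii).
\end{proof}

We can now deduce Theorem~\ref{thm:intro}, in the following more precise form.

\begin{theorem}
\label{thm:main}
Let $F=\Omega(S\times E)$, and let $G$ and $D$ be given by \eqref{eq:G} and \eqref{eq:D}. Then $G(F)/R$ is infinite, and $D$ is a division algebra of degree $\ell^2$ over $F(t)$ with $\SK_1(D)$ infinite. Moreover, $F$ is isomorphic to the function field of the product of a complex K3 surface and a complex elliptic curve.
\end{theorem}
\begin{proof}
The statements on $G$ and $D$ follow from Proposition~\ref{prop:infinite}, together with Propositions~\ref{prop:R} and~\ref{prop:SK}. The field $\Omega$ is algebraically closed of characteristic zero and has the cardinality of the continuum, so it is abstractly isomorphic to $\C$. Transporting $S_\Omega$ and $E$ along such an isomorphism gives the last statement.
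\end{proof}

\begin{corollary}
\label{cor:rational}
There are a connected reductive group over $\C(x_1,x_2,x_3)$ and a simply connected semisimple group over $\C(x_1,x_2,x_3,x_4)$, each with infinitely many $R$-equivalence classes.
\end{corollary}
\begin{proof}
For a finite extension $K/K_0$ and a connected linear group $H$ over $K$, we have $(\Res_{K/K_0}H)(K_0)/R=H(K)/R$. Write $F$ as a finite extension of $\C(x_1,x_2,x_3)$, and apply this to $G$ and to $\SL_1(D)$. For the second group, use that $\SL_1(D)(F(t))/R=\SK_1(D)$ \cite[\S 18.2]{Vos98}.
\end{proof}

\end{document}
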